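# Polynomial Growth of Entire Minimal Graphs: The Strictly Stable Case

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction
2. Hardy Inequalities and Strict Stability
3. A Harnack Inequality on Vertical Cylinders
4. Asymptotic Analysis
5. Graphs without a Stability Margin

## 1 Introduction

Entire solutions $u:\mathbb R^n\to\mathbb R$ of the minimal surface equation are affine for $n\le 7$, and non-affine solutions exist for every $n\ge 8$ [BDG]. A long-standing conjecture, going back to Bombieri and Giusti [BG], says that every entire solution has polynomial growth, cf. [S3], [Mo], [Gu]. One difficulty is that the tangent cones of the graph at infinity may have large singular sets and are not known to be unique. Another is that the natural estimates live on ambient balls, whose radius already involves the unknown height of the graph.

Every minimal graph is stable. We prove the conjecture, in all dimensions, for graphs which are *strictly* stable. It is enough that each limit of the graph at infinity is strictly stable, with no uniformity. We assume nothing about the structure of the singular sets or the uniqueness of tangent cones. For these graphs we also get a gradient estimate which is *linear* in the height, and we relate the order of growth to the tangent cones.

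**Earlier work.** The closest result is due to Simon [S2, Theorems 2 and 5]. He proved polynomial growth when some tangent cone at infinity is $\mathbf C\times\mathbb R$, where $\mathbf C$ has an *isolated* singularity and is strictly stable and strictly minimizing. His theorem also covers exterior solutions, which we do not treat. We show that entire graphs satisfying his hypotheses satisfy ours. When $\mathbf C$ is the Simons cone, the graph was recently shown to be unique up to similarity [W]. The general interior gradient estimate [BDM] is exponential in the height. Its linear form for entire solutions is a second conjecture going back to [BG].

**Vertical translates.** Two points of the graph over the same ball of radius $r$ may have very different heights. We translate one of them to the height of the other and obtain two minimizers whose relative distance at scale $\rho$ is at most a power of $r/\rho$. Each carries a positive Jacobi field, the vertical component of its normal. We compare the two fields through Green's identity. Strict stability keeps them from concentrating where the curvature is large, so the errors are summable over all scales.

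**What is not proved.** We do not settle the conjecture for graphs having a limit at infinity which is stable but not strictly stable. For these we only obtain the criterion in Theorem 6.

### 1.1 Basic Concepts and Notations

We write $p=(x_p,s_p)\in\mathbb R^n\times\mathbb R$ and $e=(0,1)$. Open balls in $\mathbb R^{n+1}$ and $\mathbb R^n$ are denoted by $B_r(p)$ and $D_r(x)$. In integrals and infima, balls are intersected with the hypersurface at hand. We write $\operatorname{av}$ for mean values and set $2^*=2n/(n-2)$.

**Minimizers.** A *minimizer* is a non-empty area minimizing boundary $M=\partial E$ in $\mathbb R^{n+1}$. On its regular part we have the Jacobi operator and the stability form
$$L=\Delta+|A|^2,\qquad Q(f,g)=\int\langle\nabla f,\nabla g\rangle-|A|^2fg,\qquad Q(f)=Q(f,f).$$

**Definition 1.1 (Strict Stability).** The *stability margin* of $M$ is
$$\theta(M)=\inf\Big\{Q(f)\Big/\int|\nabla f|^2\ \Big|\ 0\ne f\in C_c^\infty(\operatorname{reg}M)\Big\}\in[0,1].$$
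We call $M$ **strictly stable** if $\theta(M)>0$. Restricting to $f$ supported outside $B_R(0)$ and letting $R\to\infty$ defines $\theta_\infty(M)\ge\theta(M)$.

For cones with an isolated singularity this is the usual notion of strict stability. Slicing, and testing with products, shows that $\theta(M\times\mathbb R)=\theta(M)$.

**Limits at infinity.** On a smooth non-flat minimizer $M$ we use the *curvature scale*
$$\delta(p)=\delta_M(p)=\inf_{q\in M}\max\{|p-q|,\,1/|A|(q)\}\in(0,\infty).$$
It is $1$-Lipschitz, and $|A|\le1/\delta(p)$ on $B_{\delta(p)}(p)$. A **limit at infinity** of $M$ is a limit of $\delta(p_k)^{-1}(M-p_k)$, where $p_k\in M$ and $|p_k|\to\infty$.

**Graphs.** Throughout, $u$ is a non-affine entire solution, so $n\geq 8$, and $G$ is its graph. It is a smooth minimizer. We set
$$W=\sqrt{1+|Du|^2},\qquad v=1/W,\qquad h(p,r)=\inf_{G\cap B_r(p)}v\quad(p\in G).$$
The function $v$ solves $Lv=0$. In particular, it is superharmonic on $G$.

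**Cones.** Let $K\subset\mathbb R^{m+1}$ be a singular minimizing hypercone and $\Sigma$ the regular part of its link. Let $\lambda_1(K)$ be the infimum of $\int_\Sigma|\nabla\varphi|^2-|A|^2\varphi^2$ over $\varphi\in C_c^\infty(\Sigma)$ with $\|\varphi\|_2=1$. We set
$$\gamma(K)=\frac{m-2}2-\sqrt{\frac{(m-2)^2}4+\lambda_1(K)}.$$
We denote by $\gamma_{\min}$ and $\gamma_{\max}$ the infimum and the supremum of $\gamma(K)$ over the tangent cones $K$ of $G$ at infinity.

### 1.2 Main Results

**Theorem 1 (Polynomial Growth, see Section 4.2).** *If every limit at infinity of $G$ is strictly stable, then $|u(x)|\le C(1+|x|)^d$ for some $C$ and some $d<(n-1)/2$.*

The central step is the following scale invariant estimate.

**Theorem 2 (Doubling and Linear Gradient Estimate, see Section 3.3).** *If $\theta(G)\ge\theta>0$, there is a constant $C=C(n,\theta)$ such that for all $x_0\in\mathbb R^n$ and $R>0$,*
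$$\sup_{D_{2R}(x_0)}W\le C\sup_{D_R(x_0)}W,\qquad \sup_{D_R(x_0)}W\le C\Big(1+\frac1R\sup_{D_R(x_0)}\big(u-u(x_0)\big)\Big).$$

Strict stability of an entire graph is decided at infinity.

**Theorem 3 (Strict Stability at Infinity, see Section 4.2).** *The following are equivalent:*

1. *$\theta(G)>0$.*
2. *$\theta_\infty(G)>0$.*
3. *Every limit at infinity of $G$ is strictly stable.*

**Theorem 4 (Order of Growth, see Section 4.2).** *Under these conditions, every limit point of $\log(\sup_{D_R(0)}|u|)/\log R$, as $R\to\infty$, lies in $[1+\gamma_{\min},1+\gamma_{\max}]$. Moreover,*
$$\gamma_{\max}\le\big(1-\sqrt{\theta_\infty(G)}\big)\frac{n-3}2 .$$

In Simon's setting the hypothesis can be read off from one tangent cone.

**Theorem 5 (Isolated Singularities, see Section 4.3).** *Suppose that $\mathbf C\times\mathbb R$ is a tangent cone of $G$ at infinity, where $\mathbf C$ is singular only at $0$, strictly stable, and strictly minimizing in the sense of [HS]. Then $\theta(G)>0$. In particular, the estimates of Theorem 2 hold.*

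The last result needs no stability margin.

**Theorem 6 (Growth along One Level Set, see Section 5).** *Let $u$ be any non-affine entire solution. If $|Du|\le C(1+|x|)^\mu$ on one non-empty level set, for some $\mu<1+\gamma_{\min}$, then $u$ has polynomial growth. The value $\mu=2$ is always admissible.*

## 2 Hardy Inequalities and Strict Stability

In this chapter $M$ is a smooth non-flat minimizer of any dimension $n$. Constants depend only on $n$, unless stated otherwise.

### 2.1 Minimizing Boundaries

We use the following known facts.

**(M1) Density and compactness** [Gi], [BG]. For every minimizer $\partial E$ and $p\in\partial E$, the area of $\partial E\cap B_r(p)$ is comparable to $r^n$. Both $E\cap B_r(p)$ and $B_r(p)\setminus E$ have volume at least $cr^{n+1}$. The singular set has area zero and the regular part is connected. A sequence of minimizers meeting a fixed ball subconverges to a minimizer, as measures and locally in Hausdorff distance. Near regular points of the limit, the convergence is smooth with multiplicity one.

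**(M2) Sobolev inequality** [MS]. We have $\|f\|_{2^*}\le C\|\nabla f\|_2$ for Lipschitz functions with compact support in the regular part of a minimizer.

**(M3) Poincaré and weak Harnack inequalities** [BG]. There is a $\Lambda=\Lambda(n)\ge1$ such that, for balls centered on $M$,
$$\operatorname{av}_{B_r}|f-\operatorname{av}_{B_r}f|\le Cr\operatorname{av}_{B_{\Lambda r}}|\nabla f|.$$
If $f>0$ is superharmonic on $M\cap B_{\Lambda r}$, then
$$\big(\operatorname{av}_{B_r}f^{n/(n-1)}\big)^{(n-1)/n}\le C\inf_{B_r}f.$$

**(M4) Tangent cylinders** [Gi], [S1]. Every tangent cone of $G$ at infinity has the form $\mathbf C\times\mathbb R$, for a singular minimizing cone $\mathbf C\subset\mathbb R^n$.

Applied to $v$, (M1) and (M3) give
$$h(p,2r)\le h(p,r)\le C\,h(p,2r),\qquad c\,h(p,r)\le \bar h(p,r):=r^{-n}\int_{B_r(p)}v\le C\,h(p,r).\tag{1}$$

**Lemma 2.1 (Nearby Minimizers).** *There are $c_0,\varepsilon_0>0$ with the following property. Let $y\in M$ and $0<t\le\delta_M(y)$. Then $M\cap B_{c_0t}(y)$ is a single graph with small gradient over $T_yM$.*

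*Let $M'$ be another smooth minimizer and $\varepsilon\le\varepsilon_0$. Suppose that $\operatorname{dist}(y,M')\le\varepsilon t$ and that $M'\cap B_t(y)$ lies within distance $\varepsilon t$ of $M$. Then $M'\cap B_{c_0t}(y)$ is a single normal graph over a part of $M$, of a function $w$ with*
$$t^{-1}|w|+|\nabla w|+t|\nabla^2w|\le C\varepsilon,$$
*and $\delta_{M'}\ge c_0t$ on $M'\cap B_{c_0t}(y)$.*

**Proof.** Let $t=1$. If the first claim failed along a sequence $c_0\to0$, we could rescale by $1/c_0$ and obtain a totally geodesic limit. By (M1) it is one hyperplane and the convergence is smooth with multiplicity one, a contradiction.

If $\varepsilon\to0$ along a sequence, then $M$ and $M'$ subconverge near $y$ to the same smooth sheet. After decreasing $c_0$, (M1) therefore gives the graph representation and the curvature bound for $M'$. Since $|w|\le C\varepsilon$, the derivative bounds follow from Schauder estimates for the difference of two solutions of the minimal surface equation. ∎

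In particular, along a converging sequence of minimizers, points where $\delta$ stays bounded below converge to regular points.

### 2.2 Non-Concentration of Jacobi Fields

Hardy inequalities for a Lipschitz curvature scale on minimizers are due to Lohkamp [L2]. We include a short proof of the version we need. It shows that strict stability amounts to $Q(f)\ge c\int f^2/\delta^2$, the coercivity condition used in [L1].

**Lemma 2.2 (Hardy Inequality).** *For compactly supported Lipschitz functions $f$ on $M$,*
$$\int f^2/\delta^2\le C\int|\nabla f|^2.$$
*In particular, $\int_{B_r(p)}\delta^{-2}\le Cr^{n-2}$.*

**Proof.** Fix $p\in M$, and set $B=B_{2\delta(p)}(p)$ and $\omega=\min\{\delta(p)|A|,1\}$. We claim that $\operatorname{av}_B\omega\ge c$. Otherwise we normalize a sequence of counterexamples by $p=0$ and $\delta(p)=1$. The limit has $A=0$ on its regular part in $B_2$. By analyticity and connectedness it is a hyperplane. The convergence is then smooth, which contradicts $\delta(p)=1$.

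With $f_B=\operatorname{av}_Bf$ we get
$$c|f_B|\le\operatorname{av}_B|f-f_B|+\delta(p)\operatorname{av}_B(|A||f|).$$
Let $\mathsf M$ be the maximal operator on $M$ with respect to ambient balls. Summing the Poincaré inequality over the balls $B_{2^{1-k}\delta(p)}(p)$, $k\geq0$, gives
$$|f(p)-f_B|+\operatorname{av}_B|f-f_B|\le C\delta(p)\,\mathsf M|\nabla f|(p).$$
Hence $|f|/\delta\le C\,\mathsf M(|\nabla f|+|A||f|)$. The area measure is doubling, so $\mathsf M$ is bounded on $L^2$. Stability bounds $\int|A|^2f^2$ by $\int|\nabla f|^2$, and the inequality follows. For the last claim we insert a cut-off function. ∎

We repeatedly use the identity
$$Q(f\varphi)=\int f^2|\nabla\varphi|^2-\varphi^2f\,Lf,\tag{2}$$
valid for smooth $f$ and compactly supported Lipschitz $\varphi$. The next result is a weighted estimate of Agmon type [Ag].

**Proposition 2.3 (Non-Concentration).** *Let $p\in M$ and $\theta>0$, and suppose that $Q(\varphi)\ge\theta\int|\nabla\varphi|^2$ for all $\varphi$ supported in $B_{4r}(p)$. Let $f>0$ be smooth and superharmonic on $B_{4\Lambda r}(p)$, with $-Lf\le \kappa r^{-2}f$ on $B_{4r}(p)$. Set $\delta_r=\min\{\delta,r\}$. Then*
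$$\int_{B_r(p)}\Big(\frac r{\delta_r}\Big)^{2\alpha}\Big(|\nabla f|^2+\frac{f^2}{\delta_r^2}\Big)\le C\,r^{n-2}\Big(\inf_{B_r(p)}f\Big)^2,$$
*where $\alpha=\alpha(n,\theta)\in(0,1)$ and $C=C(n,\theta,\kappa)$.*

**Proof.** Let $r=1$. By (2) and (M2),
$$\|f\|_{L^{2^*}(B_a)}\le C(b-a)^{-1}\|f\|_{L^2(B_b)}\qquad\text{for }2\le a<b<4.$$
We interpolate $L^2$ between $L^1$ and $L^{2^*}$ and absorb by the usual iteration over radii. Together with (M3) this gives
$$\|f\|_{L^{2^*}(B_2)}\le C\|f\|_{L^1(B_4)}\le C\inf_{B_1}f.\tag{3}$$

Now take $\varphi=\chi\,\delta_1^{-\alpha}$, where the cut-off $\chi$ equals $1$ on $B_1$ and is supported in $B_2$. Lemma 2.2, (M2), (2) and $|\nabla\delta_1|\le1$ yield
$$\int|\nabla(f\varphi)|^2+\frac{f^2\varphi^2}{\delta_1^2}\le\frac{C(n)}\theta\,Q(f\varphi)\le\frac{C(n)}\theta\,\alpha^2\int\frac{f^2\varphi^2}{\delta_1^2}+C\int_{B_2}f^2\delta_1^{-2\alpha}.$$
We choose $\alpha\le2/n$ so small that the first term on the right can be absorbed. The last integral is at most
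$$\|f\|^2_{L^{2^*}(B_2)}\Big(\int_{B_2}\delta_1^{-n\alpha}\Big)^{2/n}\le C\Big(\inf_{B_1}f\Big)^2,$$
by (3) and Lemma 2.2. Finally, $\varphi|\nabla f|\le|\nabla(f\varphi)|+f\varphi/\delta_1$ on $B_1$. ∎

### 2.3 Localization and Ground States

**Proposition 2.4 (Localization).** *We have $\theta_\infty(M)>0$ if and only if every limit at infinity of $M$ is strictly stable.*

The proof combines the IMS localization formula with the nested localization argument of Lindner and Seidel [LS].

**Proof.** Let $M_\infty=\lim\delta(p_k)^{-1}(M-p_k)$. A test function on $\operatorname{reg}M_\infty$ can be transplanted to $M$. The transplanted supports lie within distance $C\delta(p_k)$ of $p_k$, and $\delta\ge c\,\delta(p_k)$ on them. They therefore leave every compact set, whether or not $\delta(p_k)$ stays bounded. Thus $\theta(M_\infty)\ge\theta_\infty(M)$.

For the converse, write $\mathcal R(f)=Q(f)/\int|\nabla f|^2$. Say that a subset of $M$ has *size at most $N$* if all its points $y,z$ satisfy $|y-z|+\delta(z)\le N\delta(y)$.

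Let $\phi(t)=\cos(\pi t/2)$ on $[-1,1]$ and $\phi=0$ elsewhere, so that $\sum_{k\in\mathbb Z}\phi(t-k)^2=1$. For $T\ge1$, $k\in\mathbb Z$ and $l\in\mathbb Z^{n+1}$ we set
$$\chi_{k,l}(y)=\phi\big(T^{-1}\log\delta(y)-k\big)\prod_{i=1}^{n+1}\phi\big(e^{-(k+2)T}y_i-l_i\big).$$
On the support of $\chi_{k,l}$ we have $e^{(k-1)T}\le\delta\le e^{(k+1)T}$. Hence the supports have size at most some $N(T)$, and
$$\sum\chi_{k,l}^2=1,\qquad\sum|\nabla\chi_{k,l}|^2\le CT^{-2}\delta^{-2}.$$
For compactly supported $f$ we have
$$\sum Q(\chi_{k,l}f)=Q(f)+\int f^2\sum|\nabla\chi_{k,l}|^2,$$
and the same formula holds for the Dirichlet integral. By Lemma 2.2, one of the non-zero pieces satisfies $\mathcal R(\chi_{k,l}f)\le\mathcal R(f)+CT^{-2}$.

Suppose that $\theta_\infty(M)=0$. Choose $f_i$ supported outside $B_i(0)$ with $\mathcal R(f_i)\le4^{-i}$. We localize $f_i$ successively with $T=2^i,2^{i-1},\dots,2$. This gives non-zero functions $f_{i,i},\dots,f_{i,1}$ with decreasing supports. The support of $f_{i,j}$ has size at most $N(2^j)$, and $\mathcal R(f_{i,j})\le C4^{-j}$.

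Pick $p_i\in\operatorname{supp}f_{i,1}$ and pass to a limit $M_\infty$ of $\delta(p_i)^{-1}(M-p_i)$. For fixed $j$, the rescaled supports of $f_{i,j}$ stay in a bounded region where $\delta\ge1/N(2^j)$. The convergence is smooth there. Transplanting to $M_\infty$ changes $\mathcal R(f_{i,j})$ by $o(1)$, because (M2) controls the $L^2$-norm. So $\theta(M_\infty)\le C4^{-j}$ for every $j$, that is, $\theta(M_\infty)=0$. ∎

The next lemma is a form of the ground state alternative, cf. [PT].

**Lemma 2.5 (Ground States).** *If $\theta(M)=0<\theta_\infty(M)$, then every positive Jacobi field $w$ on $M$ lies in $L^{2^*}(M)$.*

**Proof.** Choose test functions $f_k$ with $\int|\nabla f_k|^2=1$ and $Q(f_k)\to0$. They are bounded in $L^{2^*}$, and $Q(f_k)=\int w^2|\nabla(f_k/w)|^2$ by (2). Since $M$ is connected, a subsequence converges in $L^2_{loc}$ to $aw\in L^{2^*}$, for some constant $a$.

Suppose that $a=0$. Let $\xi$ be a cut-off which vanishes on a sufficiently large ball and equals $1$ outside a larger one. Then
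$$1-Q(f_k)=\int|A|^2(\xi f_k)^2+o(1)\le\big(1-\tfrac12\theta_\infty\big)\int|\nabla(\xi f_k)|^2+o(1)\le1-\tfrac12\theta_\infty+o(1).$$
This contradicts $Q(f_k)\to0$. ∎

## 3 A Harnack Inequality on Vertical Cylinders

We return to the graph $G$. The estimates (1) compare $h(p,r)$ and $h(q,r)$ when $|p-q|\le r$. We now extend this to the case where only the horizontal distance of $p$ and $q$ is at most $r$.

### 3.1 Vertical Translates

This section does not use strict stability.

**Lemma 3.1 (Distance of Translates).** *Let $p,q\in G$ with $|x_p-x_q|\le r$, and set $G'=G-(s_q-s_p)e$. For $\rho\ge r$, every point of $G\cap B_\rho(p)$ lies within distance*
$$C\rho\,(r/\rho)^{1/(n+1)}$$
*of $G'$. Every point of $G'\cap B_\rho(p)$ lies within the same distance of $G$.*

**Proof.** Let $I$ be the interval between $0$ and $s_q-s_p$. For $t\in I$, the intermediate value theorem gives a point $q_t\in G$ with $|q_t-(p+te)|\le r$. By (1),
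$$\int_{B_{2\rho}(p+te)}v\le C\rho^nh(q_t,r)\le C(\rho/r)^n\int_{B_{2r}(p+te)}v.$$
The map $(y,t)\mapsto y-te$ takes $G\times I$ bijectively onto the region $Z$ between $G$ and $G'$, with Jacobian $v$. Integrating over $I$ we get
$$|Z\cap B_{2\rho}(p)|\le C(\rho/r)^n|B_{2r}|=Cr\rho^n.$$

Let $y\in G\cap B_\rho(p)$ and $d=\operatorname{dist}(y,G')\le2\rho$. The ball $B_{d/2}(y)$ misses $G'$, so one of the two sides of $G$ in this ball belongs to $Z$. Now (M1) gives $cd^{n+1}\le Cr\rho^n$. The argument for $y\in G'$ is the same. ∎

One consequence is
$$\delta(p)\le C\big(\delta(q)+|x_p-x_q|\big)\qquad\text{for all }p,q\in G.\tag{4}$$
Indeed, if $|x_p-x_q|/\delta(p)$ is small, Lemmas 3.1 and 2.1 apply with $\rho=t=\delta(p)$ and give $\delta(q)\ge c_0\delta(p)$.

That $u$ is defined on all of $\mathbb R^n$ enters through the projection formula
$$\int_{G\cap(U\times\mathbb R)}v=|U|\qquad\text{for measurable }U\subset\mathbb R^n.\tag{5}$$
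To use it, fix $x_0$ and $R$. Let $J$ be the interval of integers $j$ with $u(x_0)+jR\in u(D_R(x_0))$, and choose points
$$q_j\in G\cap(D_R(x_0)\times\mathbb R)\quad\text{of height } u(x_0)+jR,\qquad j\in J.\tag{6}$$
The balls $B_{R/2}(q_j)$ are disjoint and project into $D_{2R}(x_0)$. Hence (5) implies
$$\sum_{j\in J}h(q_j,R)\le C(n).\tag{7}$$

### 3.2 The Harnack Inequality

**Theorem 3.2 (Harnack Inequality on Vertical Cylinders).** *If $\theta(G)\ge\theta>0$, then*
$$h(q,r_0)\le C(n,\theta)\,h(p,r_0)\qquad\text{for all }p,q\in G\text{ with }|x_p-x_q|\le r_0.$$

**Proof.** Constants may now depend on $n$ and $\theta$. We write
$$h(\rho)=h(p,\rho),\qquad h'(\rho)=h(q,\rho),\qquad X=h'/h.$$
By (1) we have $X(\rho)\le C$ for $\rho\ge|p-q|$. In particular, $X$ is bounded on $[r_0,\infty)$, although not yet uniformly.

We will show that, for some $\beta=\beta(n,\theta)>0$ and all sufficiently small $\sigma>0$,
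$$X(r)\le C+C\sigma^\beta\sup_{\rho\ge r}X(\rho)\qquad\text{whenever }r\ge r_0/\sigma,\tag{8}$$
with $C$ independent of $\sigma$. This suffices. We fix $\sigma$ with $C\sigma^\beta\le1/2$, take the supremum over $r\ge r_0/\sigma$ and absorb. Then $X(r_0/\sigma)\le C$, and (1) gives $X(r_0)\le C$.

To prove (8) we translate and scale so that $p=0$ and $r=1$. Thus $|x_q|\le\sigma$. Let $G'=G-s_qe$, and let $v'$ and $q'=(x_q,0)$ be the translates of $v$ and $q$. We fix a power $R\ge\max\{|q|,4\}$ of $2$.

**Step 1. A substitute for the Green's function.** Let $\Omega=G\cap(D_{100\Lambda R}(0)\times\mathbb R)$. Let $0\le\psi\le1$ be smooth, equal to $1$ on $B_1$ and supported in $B_2$. The form $Q$ is coercive on $H_0^1(\Omega)$. So $Q(g)/\int\psi g^2$ attains its minimum $\lambda$ at a smooth function $g>0$, and
$$-Lg=\lambda\psi g.$$
We have $c\le\lambda\le C$. The lower bound follows from strict stability and (M2), and the upper bound from testing with a cut-off. The function $g$ is superharmonic. We set $k(\rho)=\inf_{B_\rho}g$ and normalize $k(1)=1$. We claim that
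$$\rho^{n-2}k(\rho)h(\rho)\le C\,h(1)\qquad\text{for }1\le\rho\le R.\tag{9}$$

We use a truncation, as in [LSW]. Set $t=k(\rho)/h(\rho)$ and $g_t=\min\{g,tv\}\in H_0^1(\Omega)$. Then $g_t\ge k(\rho)$ on $B_\rho$. Since $g_t=tv$ where $g-g_t>0$, we have
$$Q(g_t,g-g_t)=t\,Q(v,g-g_t)=0.$$
Using strict stability and (M2), we conclude that
$$c\rho^{n-2}k(\rho)^2\le Q(g_t)=Q(g,g_t)=\lambda\int\psi g\,g_t\le\lambda t\int_{B_2}gv\le C\,t\,h(1).$$
The last inequality uses the $L^2$-bounds for $g$ and $v$ from Proposition 2.3. This is (9).

**Step 2. Transplanting $v'$ to $G$.** For $y\in G$ and $\rho\ge1$ we set
$$\langle y\rangle=\max\{1,|y|\},\qquad\bar\delta(y)=\min\{\delta(y),\langle y\rangle\},\qquad\eta(\rho)=(\sigma/\rho)^{1/(2n+2)}.$$
We also set
$$\ell(y)=\eta(\langle y\rangle)\langle y\rangle,\qquad U=\{\bar\delta>\ell\}\subset G,\qquad[f]=|\nabla f|+|f|/\bar\delta .$$

By Lemma 3.1, inside $B_{3\langle y\rangle}$ each of $G$ and $G'$ lies within distance $C\eta(\langle y\rangle)\,\ell(y)$ of the other. For $y\in U$ and small $\sigma$, Lemma 2.1 therefore applies with $t=\bar\delta(y)$ and $\varepsilon=C\eta(\langle y\rangle)$.

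Let $\Psi(y)$ be the point of $G'$ on the normal line of $G$ through $y$ which is closest to $y$. Locally, $\Psi$ is the normal graph map of Lemma 2.1. It is injective, since $y$ is the unique point of $G$ nearest to $\Psi(y)$. So $\Psi$ is a diffeomorphism from $U$ onto an open subset of $G'$.

Under $\Psi$ the metrics differ by a relative error $O(\eta)$, and the functions $|A|^2$ differ by $O(\eta/\bar\delta^2)$, where $\eta=\eta(\langle y\rangle)$. As $v'$ is a Jacobi field on $G'$, the function $F=v'\circ\Psi$ satisfies
$$|Q(F,\varphi)|\le C\int\eta\,[F]\,[\varphi]\tag{10}$$
for all Lipschitz $\varphi$ with compact support in $U$.

We also need to compare curvature scales. Set $t'=\min\{\delta_{G'}(\Psi(y)),\langle y\rangle\}$. Lemma 2.1 gives $t'\ge c_0\bar\delta(y)$. We may thus apply it again at $\Psi(y)$, at scale $t'$, with $G$ and $G'$ interchanged. This yields
$$\bar\delta(y)\ge c_0\min\{\delta_{G'}(\Psi(y)),\langle y\rangle\}.\tag{11}$$

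**Step 3. Estimates on annuli.** For $\rho=1,2,4,\dots,R$ let $A_\rho=\{y\in G\mid\rho\le\langle y\rangle<2\rho\}$. We have $\Psi(A_\rho\cap U)\subset B_{4\rho}(q')$. So (11) and Proposition 2.3, applied on $G'$, give
$$\int_{A_\rho\cap U}[F]^2\le C\rho^{n-2}h'(\rho)^2.$$

Next we cover $A_\rho$ by a bounded number of balls of radius $\rho/100$ centered on $A_\rho$. On each of them Proposition 2.3 applies to $g$ with $\kappa\le C$, because for $\rho\ge4$ the four times larger balls miss the support of $\psi$. By (M3), the infimum of $g$ on each ball is at most $C\operatorname{av}_{B_{4\rho}}g\le Ck(\rho)$. Hence
$$\int_{A_\rho}[g]^2\le C\rho^{n-2}k(\rho)^2,\qquad\int_{A_\rho\cap\{\bar\delta\le3\ell\}}[g]^2\le C\eta(\rho)^{2\alpha}\rho^{n-2}k(\rho)^2.$$
The Cauchy–Schwarz inequality and (9) now give
$$\int_{A_\rho\cap U}[F][g]\le C\,h(1)X(\rho),\qquad\int_{A_\rho\cap U\cap\{\bar\delta\le3\ell\}}[F][g]\le C\,\eta(\rho)^\alpha h(1)X(\rho).\tag{12}$$

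**Step 4. Green's identity.** We use the cut-offs
$$\zeta=\min\{1,(\bar\delta/\ell-2)^+\},\qquad\chi=\min\{1,(2-|y|/R)^+\},\qquad\xi=\zeta\chi.$$
The function $\xi$ has compact support in $U\cap\Omega$. Since $\bar\delta$ and $\ell$ are $1$-Lipschitz, $|\nabla\xi|\le C/\bar\delta$. Also, $\nabla\xi=0$ almost everywhere outside $\{\bar\delta\le3\ell\}\cup A_R$. We have
$$\lambda\int\psi\,\xi\,gF=Q(g,\xi F)=Q(F,\xi g)+\int\langle\nabla\xi,F\nabla g-g\nabla F\rangle.$$
By (10) and (12), the right hand side is at most
$$C\,h(1)\Big(X(R)+\sum_{\rho=1,2,4,\dots,R}\eta(\rho)^\alpha X(\rho)\Big).$$

For the left hand side, Lemma 2.2 shows that $B_1\cap\{\zeta<1\}$ has area at most $C\eta(1)^2$. For small $\sigma$ this is less than half the area of $G\cap B_1$. On the rest of $G\cap B_1$ we have $\psi=\xi=1$, $g\ge1$ and $F\ge h'(4)\ge c\,h'(1)$. So the left hand side is at least $c\,h'(1)$.

We divide by $h(1)$ and use $X(R)\le C$ and $\sum_\rho\eta(\rho)^\alpha\le C\sigma^{\alpha/(2n+2)}$. This proves (8) with $\beta=\alpha/(2n+2)$. ∎

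### 3.3 Gradient Estimates

**Proof of Theorem 2.** Let $p=(x_0,u(x_0))$. For $q\in G$ over $D_R(x_0)$, Theorem 3.2 gives $v(q)\ge h(q,R)\ge c\,h(p,R)$. On the other hand, $B_R(p)$ projects into $D_R(x_0)$. Thus
$$\frac1{h(p,R)}\le\sup_{D_R(x_0)}W\le\frac C{h(p,R)}.\tag{13}$$
The doubling estimate follows from (1).

Let $m=\sup_{D_R(x_0)}(u-u(x_0))$ and $U=\{x\in D_R(x_0)\mid u(x)>u(x_0)-R\}$. The subgraph of $u$ has volume at least $cR^{n+1}$ in $B_R(p)$, so $|U|\ge cR^n$.

The part of $G$ over $U$ is covered by the balls $B_{3R}(q_j)$, with $q_j$ as in (6) and $j\ge0$. There are at most $1+m/R$ of these. By (5), (1) and Theorem 3.2,
$$cR^n\le C(1+m/R)\,R^n\,h(p,R).$$
Together with (13) this is the gradient estimate. ∎

The doubling estimate already implies polynomial growth when $\theta(G)>0$.

## 4 Asymptotic Analysis

We now identify the limits of $v$ on tangent cones. This gives the order of growth and rules out the ground state alternative of Lemma 2.5. We assume $0\in G$ and write $h(R)=h(0,R)$ and $\bar h(R)=\bar h(0,R)$. Constants may depend on $u$.

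### 4.1 Jacobi Fields on Tangent Cones

Let $K$ be an $m$-dimensional singular minimizing hypercone. Testing with products of a radial function and $\varphi\in C_c^\infty(\Sigma)$ gives
$$\int_\Sigma|A|^2\varphi^2\le(1-\theta(K))\int_\Sigma\Big(|\nabla\varphi|^2+\frac{(m-2)^2}4\varphi^2\Big).\tag{14}$$
Hence $\gamma(K)\le(1-\sqrt{\theta(K)})(m-2)/2$. For tangent cones of graphs we gain one dimension.

**Lemma 4.1 (Exponents of Tangent Cylinders).** *Every tangent cone $K=\mathbf C\times\mathbb R$ of $G$ at infinity satisfies $\theta(K)\ge\theta_\infty(G)$ and*
$$\gamma(K)\le\big(1-\sqrt{\theta_\infty(G)}\big)\frac{n-3}2.$$

**Proof.** Test functions on $\operatorname{reg}K$ vanish near the origin. They transplant to functions on $G$ with supports tending to infinity. So $\theta(\mathbf C)=\theta(K)\ge\theta_\infty(G)$.

Exhaust the regular part of the link of $\mathbf C$ by compact domains. Their normalized first eigenfunctions subconverge to a positive solution $\varphi$ of $(\Delta+|A|^2+\lambda_1(\mathbf C))\varphi=0$. Then $|x|^{-\gamma(\mathbf C)}\varphi(x/|x|)$ is a positive Jacobi field on $\operatorname{reg}K$, homogeneous of degree $-\gamma(\mathbf C)$.

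Applying the identity (2) on the link of $K$ to its restriction, we find
$$\lambda_1(K)\ge-\gamma(\mathbf C)\big(n-2-\gamma(\mathbf C)\big).$$
Thus $\gamma(K)\le\gamma(\mathbf C)$, and we conclude from (14) for $\mathbf C$, where $m=n-1$. ∎

The next proposition separates variables as in [CHS], but on a singular link. Related results for blow-ups of solutions of minimal growth are in [L2].

**Proposition 4.2 (Induced Jacobi Fields).** *Let $\theta_\infty(G)>0$, $R_j\to\infty$ and $R_j^{-1}G\to K$. Set $\gamma=\gamma(K)$ and $\gamma'=n-2-\gamma$. Then the functions $f_j=v(R_j\,\cdot)/h(R_j)$ subconverge, smoothly on compact subsets of $\operatorname{reg}K$, to*
$$f(\rho\omega)=(a\rho^{-\gamma}+b\rho^{-\gamma'})\,\varphi_1(\omega),\qquad\rho>0,\ \omega\in\Sigma,$$
*where $\varphi_1>0$, $a,b\ge0$ and $a+b>0$. Moreover, $\int_{B_t}f_j\to\int_{B_t}f$ for all $t>0$, and*

1. *if $\theta(G)>0$, then $b=0$;*
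2. *if $v\in L^{2^*}(G)$, then $a=0$.*

**Proof.** By (1) and (M3), on each ball $B_t$ the $f_j$ are bounded below by a positive constant and bounded in $L^{n/(n-1)}$. Interior elliptic estimates give a positive Jacobi field $f$ as a limit. The integrals converge by uniform integrability.

Let $d=\operatorname{dist}(\cdot,\operatorname{sing}K)$. The curvature scales of $R_j^{-1}G$ are $1$-Lipschitz and tend to $0$ at singular points of $K$. So their upper limit is at most $d$. We apply Proposition 2.3 on small balls covering an annulus and pass to the limit. Since $d(y)\le|y|$, we get
$$\int_{K\cap(B_{2t}\setminus B_t)}|\nabla f|^2+f^2/d^2\le C\,t^{n-2}\Big(\inf_{B_{2t}}f\Big)^2\qquad\text{for all }t>0.\tag{15}$$
Let $H_0^1(\Sigma)$ be the closure of $C_c^\infty(\Sigma)$ in $H^1(\Sigma)$. Cutting off where $d$ is small and using (15), we see that
$$\int\chi(\rho)f(\rho\,\cdot)\,d\rho\in H_0^1(\Sigma)\qquad\text{for all }\chi\in C_c^\infty(0,\infty).\tag{16}$$

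By (14) and $\theta(K)>0$, the form $\int_\Sigma|\nabla\varphi|^2-|A|^2\varphi^2$ is continuous on $H_0^1(\Sigma)$. It becomes coercive after adding a multiple of $\|\varphi\|_2^2$. The inclusion $H_0^1(\Sigma)\subset L^2(\Sigma)$ is compact. Indeed, (M2) on $K$ gives a uniform $L^{2^*}$-bound, $\Sigma$ has finite area, and Rellich's theorem applies on compact subdomains.

So there is an orthonormal basis of eigenfunctions $\varphi_k$ with eigenvalues $\lambda_k$. As $\Sigma$ is connected, $\lambda_1=\lambda_1(K)$ is simple and $\varphi_1>0$.

Set $c_k(\rho)=\int_\Sigma f(\rho\omega)\varphi_k(\omega)$. We test $Lf=0$ with products of a radial function and smooth approximations of $\varphi_k$. By (16) we may use the eigenvalue equation in the limit, and obtain
$$c_k''+\frac{n-1}\rho\,c_k'=\frac{\lambda_k}{\rho^2}\,c_k.$$
Hence $c_k=a_k\rho^{-\gamma_k}+b_k\rho^{-\gamma_k'}$, where $\gamma_1=\gamma$, $\gamma_1'=\gamma'$, and $\gamma_k<\gamma<\gamma'<\gamma_k'$ for $k\ge2$. From (15) we get
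$$t^{-1}\int_t^{2t}c_k^2\,d\rho\le C\Big(\inf_{B_{2t}}f\Big)^2\le C\,c_1(t)^2.$$
Letting $t\to\infty$ and $t\to0$ shows that $a_k=b_k=0$ for $k\ge2$. The signs of $a$ and $b$ follow from $f>0$.

If $\theta(G)>0$, Proposition 2.3 also applies on balls centered at $0$, so $\nabla f\in L^2(K\cap B_1)$. As $\gamma'>(n-2)/2$, this forces $b=0$.

Now let $v\in L^{2^*}(G)$. For large $R$ and $T>2R$ we apply (2) to $v$ and a cut-off which equals $1$ on $B_T\setminus B_{2R}$ and is supported in $B_{2T}\setminus B_R$. With (M2), Proposition 2.3 and Hölder's inequality we get
$$\|v\|^2_{L^{2^*}(B_T\setminus B_{2R})}\le CR^{n-2}h(R)^2+C\|v\|^2_{L^{2^*}(G\setminus B_T)}.$$
We let $T\to\infty$ and then take $R=R_j$. It follows that $f\in L^{2^*}(K\setminus B_2)$. As $\gamma<(n-2)/2$, this forces $a=0$. ∎

Consider the limit points of $\log_2(\bar h(R)/\bar h(2R))$ as $R\to\infty$. In case 1 each of them equals $\gamma(K)$, and in case 2 each equals $n-2-\gamma(K)$, for some tangent cone $K$. Summing over dyadic radii and using (1), we obtain
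$$\theta(G)>0\quad\Longrightarrow\quad R^{-\gamma_{\max}-o(1)}\le h(R)\le R^{-\gamma_{\min}+o(1)},\tag{17}$$
$$\theta_\infty(G)>0\text{ and }v\in L^{2^*}(G)\quad\Longrightarrow\quad h(R)\le R^{-(n-2-\gamma_{\max})+o(1)}.\tag{18}$$

### 4.2 Criticality and the Order of Growth

**Proof of Theorem 3.** Clearly 1 implies 2, and 2 is equivalent to 3 by Proposition 2.4. It remains to exclude $\theta(G)=0<\theta_\infty(G)$. We show that $v$ would then decay too fast for $G$ to be entire.

By Lemma 2.5 we have $v\in L^{2^*}(G)$. By Lemma 4.1, $n-2-\gamma_{\max}>(n-1)/2$. So (18) gives an $\varepsilon>0$ with
$$h(\rho)\le C\rho^{-(n-1)/2-\varepsilon}\qquad\text{for }\rho\ge1.$$

Let $r$ be large. For $\rho=r,2r,4r,\dots$ set
$$Z_\rho=G\cap(D_r(0)\times\mathbb R)\cap(B_{2\rho}\setminus B_\rho).$$
This set is covered by $C\rho/r$ balls of radius $r$, so its area is at most $C\rho r^{n-1}$. By (4), $\delta\le Cr$ on $Z_\rho$. Proposition 2.3, on balls covering the annulus, yields
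$$\int_{Z_\rho}v\le Cr\,(\rho r^{n-1})^{1/2}\Big(\int_{B_{2\rho}\setminus B_\rho}\frac{v^2}{\delta^2}\Big)^{1/2}\le Cr^{(n+1)/2}\rho^{(n-1)/2}h(\rho)\le Cr^{(n+1)/2}\rho^{-\varepsilon}.$$
Also $\int_{B_r}v\le Cr^nh(r)\le Cr^{(n+1)/2}$. Summing and using (5), we get $|D_r|\le Cr^{(n+1)/2}$ with $C$ independent of $r$. This is false for large $r$. ∎

**Proof of Theorems 4 and 1.** The tangent cones are vertical, so $h(R)\to0$. The mean value theorem, Theorem 2 and (13) give
$$c\,R/h(R)\le\sup_{D_R(0)}|u|\le C\,R/h(R)\qquad\text{for large }R.$$
Theorem 4 now follows from (17) and Lemma 4.1.

Under the hypothesis of Theorem 1, Theorem 3 gives $\theta_\infty(G)\geq\theta(G)>0$. Then $1+\gamma_{\max}<(n-1)/2$, and any $d$ between these two numbers has the asserted property. ∎

### 4.3 Isolated Singularities

Let $\mathbf C$ be as in Theorem 5. We use three known results.

- The cylinder $\mathbf C\times\mathbb R$ is the only tangent cone of $G$ at infinity [S2, Theorem 2].
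- A minimizer in $\mathbb R^n$ lying weakly on one side of $\mathbf C$ is either $\mathbf C$ or a dilate of one of two smooth leaves $S_\pm$ asymptotic to $\mathbf C$ [HS, Theorem 2.1]. On $S_\pm$, with unit normal $\nu$, the Jacobi field $|\langle x,\nu\rangle|$ is positive. Since $\mathbf C$ is strictly stable and strictly minimizing, this field is comparable to $|x|^{-\gamma(\mathbf C)}$ [HS, Theorem 3.2].
- A smooth complete embedded minimal hypersurface on one side of $\mathbf C\times\mathbb R$, with density at infinity less than twice that of $\mathbf C$, is a dilate of $S_\pm\times\mathbb R$ [ES, Theorem 1.1].

**Proof of Theorem 5.** The limits at infinity of $S_\pm$ are translates of $\mathbf C$. So $\theta_\infty(S_\pm)>0$ by Proposition 2.4. The leaves have dimension $m=n-1$, and $\gamma(\mathbf C)<(m-2)/2$. Hence $|\langle x,\nu\rangle|\notin L^{2m/(m-2)}(S_\pm)$, and Lemma 2.5 gives $\theta(S_\pm)>0$.

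Let $p_k=(x_k,s_k)\in G$ tend to infinity. Then $r_k=|x_k|\to\infty$, and we may assume that the $s_k$ have a common sign. The graphs $G_k=r_k^{-1}(G-s_ke)$ lie weakly on one side of $r_k^{-1}G$. So they subconverge to a minimizer $M$ lying weakly on one side of $\mathbf C\times\mathbb R$. By the monotonicity formula, the density of $M$ at infinity is at most that of $\mathbf C$.

Suppose that the normal of $M$ is not horizontal at some regular point. By (1), the gradients of the graphs $G_k$ are then uniformly bounded on each ambient ball, so $M$ is smooth. The theorem of [ES] shows that $M$ is a vertical cylinder, a contradiction.

Hence $M$ is a vertical cylinder. By [HS] it is $\mathbf C\times\mathbb R$ or a dilate of $S_\pm\times\mathbb R$, and so it is strictly stable.

The points $(x_k/r_k,0)$ subconverge to a regular point of $M$, so $\delta(p_k)\ge cr_k$. By (4) we also have $\delta(p_k)\le Cr_k$. Thus every limit at infinity of $G$ is similar to such an $M$, and Theorem 3 applies. ∎

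## 5 Graphs without a Stability Margin

One half of the comparison in Theorem 3.2 has a weaker substitute which holds for every entire graph. Positive Jacobi fields on a cone always decay at least at the rate given by $\gamma$. We use this through a test function argument of Simon, cf. [S4].

**Proof of Theorem 6.** Simons' eigenvalue estimate, in the singular version of [Z], gives $\lambda_1(K)\le-(n-1)$ for every non-flat minimizing cone $K\subset\mathbb R^{n+1}$. Therefore $\gamma_{\min}\ge(n-1)/(n-2)>1$, which proves the last claim.

We may assume that $\mu\ge0$, that $0\in G$, and that the level set is $\{u=0\}$. We fix $\gamma>0$ with $\mu-1<\gamma<\gamma_{\min}$.

**Step 1.** We claim that
$$h(0,R)\ge cR^{-\mu}\qquad\text{for }R\ge1.\tag{19}$$
Otherwise $R_j^\mu h(0,R_j)\to0$ along a sequence $R_j\to\infty$ with $R_j^{-1}G\to\mathbf C\times\mathbb R$. Choose $x\in\operatorname{reg}\mathbf C$ with $|x|=1/2$. The convergence is smooth near $(x,0)$, and the limit is transversal to $\{s=0\}$. So there are points $y_j\in G\cap\{s=0\}$ with $y_j/R_j\to(x,0)$.

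The interior Harnack inequality near $y_j$ and (1) give $v(y_j)\le C\,h(0,R_j)$. This contradicts the hypothesis on the level set.

**Step 2.** We claim that there is a $T\ge2$ with the following property. For all $q\in G$ and $\rho\ge T(1+|x_q|)$, some $t\in[2,T]$ satisfies
$$\bar h(q,t\rho)\le t^{-\gamma}\,\bar h(q,\rho).$$

If not, we take counterexamples $q_j,\rho_j$ for $T_j\to\infty$. By Lemma 3.1, the hypersurfaces $\rho_j^{-1}(G-q_j)$ and $\rho_j^{-1}G$ subconverge to the same tangent cone $K$. By (1), the rescaled functions $v/\bar h(q_j,\rho_j)$ subconverge to a Jacobi field $f$ on $\operatorname{reg}K$ with
$$\inf_{B_t}f\ge c\,t^{-\gamma}\qquad\text{for all }t\ge2.\tag{20}$$

Choose a smooth compact subdomain of $\Sigma$, with first Dirichlet eigenfunction $\varphi>0$ of $-\Delta-|A|^2$ and eigenvalue $\lambda>\lambda_1(K)$. We take it so large that the smaller root $\tilde\gamma$ of $\tilde\gamma(n-2-\tilde\gamma)=-\lambda$ exceeds $\gamma$. Note that $\tilde\gamma<(n-2)/2$.

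By Green's formula, $F(t)=\int f(t\omega)\varphi(\omega)$ satisfies
$$F''+\frac{n-1}tF'\le\frac\lambda{t^2}F.$$
This says that $t^{\tilde\gamma}F$ is a concave function of $\tau=t^{-(n-2-2\tilde\gamma)}\in(0,\infty)$. It is positive, hence non-decreasing in $\tau$. So $F(t)\le F(1)\,t^{-\tilde\gamma}$ for $t\ge1$, which contradicts (20).

Iterating the claim and using (1), we obtain
$$h(q,\rho')\le C(\rho/\rho')^\gamma\,h(q,\rho)\qquad\text{for }\rho'\ge\rho\ge1+|x_q|.\tag{21}$$

**Step 3.** Let $R\ge1$ and take the points $q_j$ of (6), with $x_0=0$. For $j\ne0$ we have $B_{2|j|R}(q_j)\subset B_{4|j|R}(0)$. By (21) and (19),
$$h(q_j,R)\ge h(q_j,2R)\ge c\,|j|^\gamma\,h(0,4|j|R)\ge c\,|j|^{\gamma-\mu}R^{-\mu}.$$
Since $\gamma-\mu>-1$ and $J$ is an interval containing $0$, the bound (7) gives
$$\max_{j\in J}|j|\le CR^{\mu/(1+\gamma-\mu)}.$$
Therefore $\sup_{D_R(0)}|u|\le CR^{1+\mu/(1+\gamma-\mu)}$. ∎
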